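\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,mathrsfs,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\rL}{\mathscr{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tmix}{{\rm t}_{\textsc{mix}}}
\newcommand{\trel}{{\rm t}_{\textsc{rel}}}
\newcommand{\thit}{{\rm t}_{\textsc{hit}}}
\newcommand{\dkl}{{\rm d}_{\textsc{kl}}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dd}{\mathrm{d}}
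\newcommand{\one}{\mathbf{1}}

\title{Universality of cutoff for the zero-range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the zero-range process with bounded non-decreasing rates, at positive density, on an arbitrary network with $n$ vertices. We prove that it always exhibits cutoff as $n\to\infty$. Nothing is assumed about the geometry, not even the product condition. The mixing time is of order $\thit+\trel\log n$, where $\thit$ and $\trel$ are the hitting time and the relaxation time of a single random walk, and we find the sharp constant whenever one of the two terms dominates. This gives explicit cutoffs on cycles, tori of dimension at least three, hypercubes and expanders, and contains the known mean-field asymptotics. The model has no closed equation for its one-site marginals, and we use no negative dependence. Our starting point is instead a variance bound that holds on every network, at all times and from every initial state.
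\end{abstract}

\tableofcontents

\section{Introduction}

The zero-range process was introduced by Spitzer \cite{Spitzer} together with the exclusion process. Particles hop along the edges of a graph, and the rate at which a vertex expels a particle depends only on how many it holds. When that rate is constant, the process is a closed network of single-server queues. It is a standard example of a conservative system whose macroscopic evolution is non-linear; see \cite{KL}. This paper describes how it reaches equilibrium on a general network.

\subsection{Setup}

\paragraph{Networks.} A \emph{network} is a set $V$ of $n$ vertices with symmetric conductances $c\colon V\times V\to\dR_+$ whose support is a connected graph. For $u\in\dR^V$ we set
\[
\Delta u(x):=\sum_{y}c(x,y)\,(u(y)-u(x)),\qquad \cE(u):=-\langle u,\Delta u\rangle,
\]
where $\langle\cdot,\cdot\rangle$ is the standard scalar product, with norm $|\cdot|$. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of $-\Delta$, with orthonormal eigenvectors $\psi_k$, and let $G:=\sum_{k\ge1}\lambda_k^{-1}\psi_k\psi_k^{\top}$ be the Green function. Only two statistics of the network will matter:
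\[
\trel:=\frac1{\lambda_1},\qquad \thit:=n\max_{x\in V}G(x,x).
\]
The second is the largest expected hitting time of a vertex by the walk generated by $\Delta$, started from the uniform law \cite[Chapter 2]{AF}.

\paragraph{State space and generator.} We fix bounded non-decreasing rates, normalized so that
\[
0=g(0)<g(1)\le g(2)\le\cdots,\qquad \lim_{k\to\infty}g(k)=1 .
\]
The \emph{zero-range process} $(X_t)_{t\ge0}$ with $m$ particles lives on $\Omega:=\{\eta\in\dZ_+^V:\sum_x\eta_x=m\}$ and has generator
\[
\rL f(\eta):=\sum_{x,y\in V}c(x,y)\,g(\eta_x)\left[f(\eta-\delta_x+\delta_y)-f(\eta)\right].
\]
Its \emph{density} is $\rho:=m/n$. For $\theta\in[0,1)$, let $\nu_\theta$ be the law on $\dZ_+$ with $\nu_\theta(k)\propto\theta^k/(g(1)\cdots g(k))$. The mean of $g$ under $\nu_\theta$ is $\theta$. We write $\Phi(r)$ for the parameter $\theta$ at which $\nu_\theta$ has mean $r$. The function $\Phi\colon[0,\infty)\to[0,1)$ is smooth, with $\Phi'>0$. For the \emph{unit rates} $g(k)=\one_{k\ge1}$, one has $\Phi(r)=r/(1+r)$.

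\paragraph{Convergence to equilibrium.} The semi-group $(P_t)_{t\ge0}$ is irreducible. It is reversible with respect to $\pi:=\nu_\theta^{\otimes V}(\,\cdot\,|\,\Omega)$, which does not depend on $\theta\in(0,1)$. For $\varepsilon\in(0,1)$ we set
\[
\tmix(\eta,\varepsilon):=\min\{t\ge0:\|P_t(\eta,\cdot)-\pi\|_{\textsc{tv}}\le\varepsilon\},\qquad \tmix(\varepsilon):=\max_{\eta\in\Omega}\tmix(\eta,\varepsilon).
\]
A sequence of chains exhibits \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for every $\varepsilon$. For reversible chains, cutoff requires the \emph{product condition}, namely that the spectral gap times the mixing time diverges. The converse is false in general \cite[Chapter 18]{LP}.

\paragraph{State of the art.} Salez \cite{Salez} proved that for reversible exclusion with reservoirs, the product condition implies cutoff on all networks. His proof uses a closed linear equation for the one-site marginals, together with negative dependence. For conservative exclusion, cutoff was recently obtained on tori of any dimension by Chen \cite{Chen} and by Hermon, Kozma and Salez \cite{HKS}. The latter work covers all networks satisfying a heat-kernel bound.

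For the zero-range process, the spectral gap is well studied. Morris \cite{Morris} found its order for unit rates on complete graphs and tori, and Hermon and Salez \cite{HS1} compared general networks to the complete graph. Mixing times are less understood. On the complete graph, cutoff was proved by Merle and Salez \cite{MS} for unit rates, by Hermon and Salez \cite{HS2} for bounded monotone rates, and by Tran \cite{Tran} for a class of unbounded rates. On the segment, the unit-rate process records the gaps of an exclusion process, so cutoff follows from Lacoin's theorem \cite{Lacoin}. For the symmetric process with bounded rates, we know of no published cutoff result beyond these two geometries.

\paragraph{Our contribution.} We prove that cutoff occurs on \emph{every} sequence of networks, for all bounded monotone rates. We determine the mixing time within a factor $2$ in all cases, and to first order outside one borderline regime. The complete graph and the segment turn out to represent the only two mechanisms that can delay equilibrium.

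\subsection{Results}

Define a time scale $T$ and two constants by
\[
T:=\thit+\trel\log n,\qquad \alpha:=\int_0^\rho\frac{\dd r}{1-\Phi(r)},\qquad \beta:=\frac1{2\Phi'(\rho)} .
\]
For unit rates, $\alpha=\rho+\rho^2/2$ and $\beta=(1+\rho)^2/2$. In all that follows, $g$ is fixed and $\rho$ stays in a fixed compact subset of $(0,\infty)$.

\begin{theorem}[Window and two-sided estimate]\label{th:main}
Fix $\varepsilon\in(0,\frac12)$. As $n\to\infty$, uniformly over all networks with $n$ vertices,
\begin{equation}\label{main:window}
\max_{\eta\in\Omega}\left\{\tmix(\eta,\varepsilon)-\tmix(\eta,1-\varepsilon)\right\}=o(T),
\end{equation}
and
\begin{equation}\label{main:location}
\max\{\alpha\,\thit,\ \beta\,\trel\log n\}-o(T)\ \le\ \tmix(\varepsilon)\ \le\ \alpha\,\thit+\beta\,\trel\log n+o(T).
\end{equation}
\end{theorem}

The term $\alpha\,\thit$ is the time needed to dissolve a pile of $m$ particles placed at the least accessible vertex. The term $\beta\,\trel\log n$ is the time needed for the slowest density mode to decay to the size of its equilibrium fluctuations.

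\paragraph{Cutoff.} By (\ref{main:location}) the mixing time is of order $T$, and by (\ref{main:window}) the window is of smaller order.

\begin{corollary}[Cutoff is universal]
The zero-range process exhibits cutoff along every sequence of networks with $n\to\infty$. It also exhibits cutoff from every sequence of initial states whose mixing time is of order $T$.
\end{corollary}

Some lower bound on the number of particles is needed, since $m=1$ gives an arbitrary symmetric Markov chain.

\paragraph{Mixing time.} The two sides of (\ref{main:location}) match unless $\thit$ and $\trel\log n$ are comparable.

\begin{corollary}[Location of the cutoff]\label{co:location}
For every $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)\ \sim\
\begin{cases}
\alpha\,\thit & \text{if }\ \trel\log n=o(\thit),\\
\beta\,\trel\log n & \text{if }\ \thit=o(\trel\log n).
\end{cases}
\]
\end{corollary}

When $\thit\asymp\trel\log n$ we prove cutoff, but we do not determine its position within (\ref{main:location}).

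\paragraph{Concentration.} The following estimate plays the role that negative dependence plays in \cite{Salez}. For $f\colon\Omega\to\dR$ and a configuration $\xi$ of $m-1$ particles, define $f^\xi\in\dR^V$ by $f^\xi(x):=f(\xi+\delta_x)$. Set
\[
\Lip(f)^2:=\max_\xi\cE(f^\xi).
\]

\begin{theorem}[Variance bound]\label{th:var}
There is a constant $C$, depending only on $g$ and on the range of $\rho$, such that on every network and from every deterministic initial state,
\[
\Var\left(f(X_t)\right)\le C\,(t+\thit)\,\Lip(f)^2\qquad\text{for all } t\ge0\text{ and } f\colon\Omega\to\dR .
\]
\end{theorem}

\paragraph{Proof outline.} Once the distance to equilibrium falls below $1-\varepsilon$, Theorem \ref{th:var} forces both the piles and the slow modes to be small (Section \ref{sec:conc}). Entropy inequalities (Section \ref{sec:ent}) then show that everything else relaxes in time $o(T)$ (Section \ref{sec:app}). Two observations remove the need for geometric assumptions. First, the dissolution of piles can be read off an exact identity for $\langle\eta,G\eta\rangle$. Second, the slow modes matter only when $\thit/\trel$ is at most polylogarithmic, and such a network can always be cut into polylogarithmically many cells that equilibrate quickly.

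Several ingredients are borrowed. The vectors $f^\xi$ are used in \cite{HS1} to compare Dirichlet forms. Our contraction estimate is a pointwise relative of the Bochner method of \cite{BCDP} and of the $H^{-1}$ method in hydrodynamics \cite{CY}. Deducing cutoff from a variance bound out of equilibrium is in the spirit of \cite{Wilson,SalezCurv,PS}, and the picture of a dissolving pile comes from \cite{MS,HS2}. We also use the martingale method of Lu and Yau \cite{LY}, local equilibrium arguments \cite{GPV}, spectral-profile estimates \cite{GMT}, the two-scale approach of \cite{GOVW}, and an inequality modeled on the HWI inequality \cite{OV}.

\subsection{Examples}

Conductances below equal $1$ on the edges, unless stated otherwise. We insert classical random-walk asymptotics into Corollary \ref{co:location}.
\begin{itemize}
\item On the complete graph with $c\equiv1/n$, we recover $\tmix\sim\alpha n$ from \cite{MS,HS2}.
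\item On the segment, $\tmix\sim\beta n^2\log n/\pi^2$, which agrees with \cite{Lacoin} for unit rates. On the cycle, the answer is four times smaller.
\item On the torus of fixed dimension $d\ge3$ with $n$ vertices, $\tmix\sim\alpha\,G_d\,n$. Here $G_d$ is the expected time spent at its starting point by the walk on $\dZ^d$. Dimension $2$ is borderline, and there is cutoff at a time of order $n\log n$.
\item On the hypercube $\{0,1\}^d$, $\tmix\sim\alpha\,2^d/d$.
\item On any bounded-degree expander, $\tmix\sim\alpha\,\thit$. If it is $d$-regular with diverging girth, this reads $\tmix\sim\alpha\frac{d-1}{d(d-2)}\,n$.
\end{itemize}
Cutoff holds equally on trees, percolation clusters and fractals, and with arbitrarily degenerate conductances.

\section{Concentration out of equilibrium}\label{sec:conc}

\subsection{Framework}

We work along an arbitrary sequence of networks with $n\to\infty$. We take $n$ large and pass to subsequences when convenient. The letter $C$ denotes constants that depend only on $g$ and the range of $\rho$.

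For $u\in\dR^V$ we write $\bar u$ for its average, and $\|u\|_G^2:=\langle u,Gu\rangle$. The spectral decomposition and the Cauchy--Schwarz inequality give $\langle v,u-\bar u\rangle^2\le\|v\|_G^2\,\cE(u)$, and
\begin{equation}\label{walk}
|u-\bar u|^2\le\trel\,\cE(u),\qquad \|u-\bar u\|_\infty^2\le\frac{\thit}{n}\,\cE(u),\qquad \trel\le\sum_{k\ge1}\frac1{\lambda_k}\le\thit\le n\,\trel .
\end{equation}
We write $g(\eta)$ for the vector $(g(\eta_x))_{x\in V}$, $\bar g$ for its average, and $\bar g_S$ for its average over $S\subseteq V$. Expectations are denoted by $\mu[\,\cdot\,]$, and $\Ent(h):=\pi[h\log h]-\pi[h]\log\pi[h]$. Thus $\Ent(h)=\dkl(\mu\|\pi)$ when $\mu=h\pi$ is a probability measure.

Let $\Omega_{S,M}$ and $\pi_{S,M}$ be the state space and the equilibrium law for $M$ particles on a set $S$ of size $s$. Let $\gamma_{s,M}:=\pi_{S,M}[g(\eta_x)]$. The product form gives
\begin{equation}\label{balance}
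g(\xi_x+1)\,\pi_{S,M}(\xi+\delta_x)=\gamma_{s,M}\,\pi_{S,M-1}(\xi).
\end{equation}
Set $\hat\pi:=\gamma_{n,m}\,\pi_{V,m-1}$. For any law $\mu=h\pi$ and any $w\colon\Omega_{V,m-1}\to\dR^V$, the identity (\ref{balance}) yields
\begin{equation}\label{ibp}
\mu\Big[\sum_xg(\eta_x)\,w_x(\eta-\delta_x)\Big]=\hat\pi\big[\langle w(\xi),h^\xi\rangle\big].
\end{equation}
In particular, $\hat\pi[\overline{h^\xi}]=\mu[\bar g]\le1$. In the same way, the Dirichlet form is
\[
\cD(f):=-\pi[f\rL f]=\hat\pi\big[\cE(f^\xi)\big].
\]

\begin{lemma}[Equilibrium laws]\label{lm:canon}
Let $r:=M/s$.
\begin{enumerate}[(a)]
\item We have $\min\pi_{S,M}\ge e^{-C(s+M)}$ and $\nu_{\Phi(r)}^{\otimes S}(\Omega_{S,M})\ge\frac1{e(M+1)}$.
\item Let $s\ge3$, and let $r$ lie in a fixed compact subset of $(0,\infty)$. The one-site marginal $p$ of $\pi_{S,M}$ satisfies $g(k+1)p(k+1)=\gamma_{s-1,M-k}\,p(k)$. Moreover, on its support,
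\begin{equation}\label{tails}
p(k)\ge e^{-C(1+k)},\qquad p(k+j)\le Ce^{-j/C}p(k)\quad(j\ge0).
\end{equation}
The law $\nu_{\Phi(r)}$ also satisfies (\ref{tails}).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are at most $2^{s+M}$ configurations, with unnormalized weights in $[1,g(1)^{-M}]$. This gives the first bound. The law $p$ of the particle number under $\nu_{\Phi(r)}^{\otimes S}$ has mean $M$, and it is log-concave as a convolution of log-concave sequences. Jensen's inequality gives $\log p(M)\ge\sum_kp(k)\log p(k)$. This is at least $-\log(e(M+1))$, since the geometric law maximizes entropy for a given mean.

(b) The recursion follows from the product form. Multiplying (\ref{balance}) by $1+\xi_x$ and summing over $x$ and $\xi$ gives $\gamma_{s,M}\le M/(M+s-1)$. Thus $\gamma_{s-1,M-k}$ is bounded away from $1$, and the second bound in (\ref{tails}) follows because $g(k)\to1$. Consequently $p(0)\ge1/C$, while $p(M)\ge e^{-CM}$ by (a). As $p$ is log-concave, the first bound follows. The claim about $\nu_{\Phi(r)}$ is immediate.
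\end{proof}

We use two standard facts about entropy. If $h_t$ is the density of $X_t$ with respect to $\pi$, then
\begin{equation}\label{dissip}
\frac{\dd}{\dd t}\Ent(h_t)\le-4\,\cD(\sqrt{h_t}),\qquad\text{hence}\qquad\int_0^\infty\cD(\sqrt{h_t})\,\dd t\le\Ent(h_0)\le Cn .
\end{equation}
Next, let $\mu=h\pi$ satisfy $\Ent(h)\le S$ with $S\ge1$, and let $\varepsilon\le\frac12$. Since $\mu[(\log h)_+]\le2S$, conditioning on $\{\log h\le2S/\varepsilon\}$ produces a law $\tilde\mu=\tilde h\pi$ with
\begin{equation}\label{trunc}
\|\tilde\mu-\mu\|_{\textsc{tv}}\le\varepsilon,\qquad\tilde\mu\le2\mu,\qquad\|\tilde h\|_\infty\le2e^{2S/\varepsilon}.
\end{equation}

\subsection{The variance bound}

\begin{proof}[Proof of Theorem \ref{th:var}]
We first show that $\Lip(P_tf)\le\Lip(f)$. Let $\rL'$ be the generator with $m-1$ particles, acting on the variable $\xi$. Let $a(k):=g(k+1)-g(k)\ge0$. Adding a particle at $x$ raises the rate at $x$ by $a(\xi_x)$, so the vectors $u_t(\xi):=(P_tf)^\xi$ solve
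\[
\partial_tu_t(\xi)(x)=\rL'u_t(\xi)(x)+a(\xi_x)\,\Delta u_t(\xi)(x).
\]
Since $\cE$ is convex,
\[
\partial_t\,\cE(u_t)=-2\langle\Delta u_t,\rL'u_t\rangle-2\sum_xa(\xi_x)\left(\Delta u_t(x)\right)^2\le\rL'\cE(u_t).
\]
The claim follows from the maximum principle.

Next we compute the variance from the quadratic variation of the martingale $P_{t-s}f(X_s)$. By (\ref{ibp}),
\begin{align*}
\Var(f(X_t))&=\int_0^t\hat\pi\Big[\sum_{x,y}c(x,y)\,h_s^\xi(x)\left(u_{t-s}(\xi)(y)-u_{t-s}(\xi)(x)\right)^2\Big]\dd s\\
&\le2\,\Lip(f)^2\int_0^t\hat\pi\big[\|h_s^\xi\|_\infty\big]\dd s.
\end{align*}
Applying (\ref{walk}) to the square root of $h_s^\xi$ gives $\hat\pi[\|h_s^\xi\|_\infty]\le2+2\frac{\thit}{n}\cD(\sqrt{h_s})$. Now integrate, using (\ref{dissip}).
\end{proof}

We apply this to the modes $\langle\psi_k,\eta\rangle$ and to the quadratic statistic
\[
W(\eta):=\|\eta\|_G^2-\sum_x\eta_x\,G(x,x).
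\]
Note that $0\le\|\eta\|_G^2-W(\eta)\le\rho\,\thit$ and $\|\eta\|_G^2\le\rho^2n\,\thit$. Moreover $W^\xi=W(\xi)+2G\xi$, and $\Delta G\xi=\bar\xi-\xi$. Hence
\begin{equation}\label{W}
\Lip(W)^2\le Cn\,\thit,\qquad \rL W(\eta)=-2\sum_xg(\eta_x)\Big(\eta_x-1-\frac{m-1}n\Big).
\end{equation}

\begin{corollary}[Consequences of partial mixing]\label{co:partial}
If $X_0=\eta$ and $t\ge\tmix(\eta,1-\varepsilon)$, then for all $k\ge1$,
\[
\EE\left[\langle\psi_k,X_t\rangle^2\right]\le\frac{C}{\varepsilon}\,\lambda_k\,(t+\thit),\qquad \EE\left[\|X_t\|_G^2\right]\le C\sqrt{\frac n\varepsilon}\,(t+\thit).
\]
\end{corollary}

\begin{proof}
Let $\mu$ be the law of $X_t$. The measure $\mu\wedge\pi$ has mass at least $\varepsilon$. The triangle inequality in $L^2(\mu\wedge\pi)$ therefore gives $\sqrt\varepsilon\,|\mu[f]|\le\sqrt{\Var_\mu f}+\sqrt{\pi[f^2]}$, and so
\[
\mu[f^2]\le\frac C\varepsilon\left((t+\thit)\Lip(f)^2+\pi[f^2]\right).
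\]
For $f=\langle\psi_k,\cdot\rangle$ we have $\Lip(f)^2=\lambda_k$. By exchangeability and (\ref{tails}),
\[
\pi[f^2]=\tfrac n{n-1}\Var_\pi(\eta_x)\le C\le C\lambda_k\thit .
\]
This proves the first bound, and also shows that $\pi[\|\eta\|_G^2]\le C\thit$. Thus $\pi[W^2]\le Cn\,\thit^2$, and the choice $f=W$ proves the second bound.
\end{proof}

\section{Entropy inequalities}\label{sec:ent}

Large piles dissolve slowly, so they spoil the log-Sobolev constant of the process. We prove a log-Sobolev inequality for laws that carry no large pile, and we show separately that piles force a large dissipation.

\subsection{One-site estimates}

\begin{lemma}[One dimension]\label{lm:1d}
Let $p$ be a law on $\{0,\dots,M\}$, or on $\dZ_+$ (then $M=\infty$), that satisfies (\ref{tails}). Set $b_k:=g(k+1)p(k+1)/p(k)$. For every finitely supported law $p'$ on the same set,
\[
\dkl(p'\|p)\le C\sum_{k<M}(k+1)\Big(\sqrt{g(k+1)p'(k+1)}-\sqrt{b_k\,p'(k)}\Big)^2 .
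\]
\end{lemma}

\begin{proof}
Let $f:=\sqrt{p'/p}$ and $F:=f-f(0)$. Rothaus's lemma \cite[Lemma 5.1.4]{BGL} states that $\Ent_p((F+a)^2)\le\Ent_p(F^2)+2p[F^2]$ for every constant $a$. Since $F(k)^2/p[F^2]\le1/p(k)$ and $F(0)=0$, we obtain $\dkl(p'\|p)\le C\sum_kk\,p(k)F(k)^2$. Now
\[
\sqrt{k\,p(k)}\,|F(k)|\le\sum_{i=1}^k\sqrt{\frac{k\,p(k)}{i\,p(i)}}\ \sqrt{i\,p(i)}\,|f(i)-f(i-1)|,
\]
and $\frac{kp(k)}{ip(i)}\le C(1+k-i)e^{-(k-i)/C}$. Young's convolution inequality gives
\[
\dkl(p'\|p)\le C\sum_ii\,p(i)\,(f(i)-f(i-1))^2 .
\]
This implies the claim, because $g(i)\ge g(1)$.
\end{proof}

For a law $\mu$ on $\Omega_{S,M}$ and $\xi\in\Omega_{S,M-1}$, put
\[
U_x(\xi):=\sqrt{g(\xi_x+1)\,\mu(\xi+\delta_x)},\qquad J_\mu(x,y):=\sum_\xi(1+\xi_x)\left(U_x(\xi)-U_y(\xi)\right)^2 .
\]
Let $\bar J_\mu$ be the average of $J_\mu$ over ordered pairs of distinct sites. If $\mu=f^2\pi$ on $\Omega$ with $f\ge0$, then $U_x(\xi)=\sqrt{\hat\pi(\xi)}\,f^\xi(x)$. The quantity $J_\mu(x,y)$ is \emph{additive}: if we condition on some coordinates other than $x$ and $y$, it equals the $\mu$-average of the same quantity for the conditional laws. We also set
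\[
Z_S(\eta):=\Big(\frac1{|S|}\sum_{x\in S}(1+\eta_x)^6\Big)^{1/6}.
\]
Let $\mu_x$ be the law of $\eta_x$, and let $\Gamma_k:=\mu[\bar g_{S\setminus\{x\}}\,|\,\eta_x=k]$. Summing $U_x^2$ over $\{\xi:\xi_x=k\}$ gives $g(k+1)\mu_x(k+1)$. Summing $U_y^2$ over the same set and averaging over $y\ne x$ gives $\Gamma_k\mu_x(k)$. By Minkowski's inequality,
\begin{equation}\label{mink}
\Big(\sqrt{g(k+1)\mu_x(k+1)}-\sqrt{\Gamma_k\,\mu_x(k)}\Big)^2\le\frac1{s-1}\sum_{y\ne x}\ \sum_{\xi:\,\xi_x=k}\left(U_x(\xi)-U_y(\xi)\right)^2 .
\end{equation}

\begin{lemma}[One-site marginals]\label{lm:site}
Let $s\ge4$, and let $r=M/s$ lie in a fixed compact subset of $(0,\infty)$. Let $p$ be the one-site marginal of $\pi_{S,M}$. For every law $\mu$ on $\Omega_{S,M}$,
\[
\frac1s\sum_{x\in S}\dkl(\mu_x\|p)\le C\bar J_\mu+\frac C{s^2}\,\mu[Z_S^6].
\]
\end{lemma}

\begin{proof}
We first prove that, for $s\ge3$,
\begin{equation}\label{meanrate}
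\Big(\sqrt{\mu[\bar g_S]}-\sqrt{\gamma_{s,M}}\Big)^2\le C\bar J_\mu+\frac C{s^2}\,\mu[Z_S^6].
\end{equation}
Let $\theta:=\Phi(r)$ and $w(k):=\frac1{\theta\nu_\theta(k)}\sum_{j>k}(j-r)\nu_\theta(j)$. This function is positive, and (\ref{tails}) shows that $C^{-1}\le w(k)/(1+k)\le C$. It solves $g(k)w(k-1)-\theta w(k)=k-r$. Setting $\Sigma(\eta):=\sum_xw(\eta_x)\ge s/C$, we deduce that
\[
\sum_xg(\eta_x)\,w(\eta_x-1)=\theta\,\Sigma(\eta)\qquad\text{on }\Omega_{S,M}.
\]
Since $|\Sigma(\eta)-\Sigma(\eta-\delta_x)|\le C(1+\eta_x)$, it follows that
\[
a:=\sum_\xi\sum_{x,y}\frac{w(\xi_x)}{s\,\Sigma(\xi)}\,U_x(\xi)^2=\mu\Big[\sum_x\frac{g(\eta_x)w(\eta_x-1)}{\Sigma(\eta-\delta_x)}\Big]=\theta+O\Big(\frac{\mu[Z_S^2]}s\Big).
\]
Replacing $U_x$ by $U_y$ in the definition of $a$ gives $\mu[\bar g_S]$. So Minkowski's inequality yields $(\sqrt a-\sqrt{\mu[\bar g_S]})^2\le C\bar J_\mu$. This proves (\ref{meanrate}) with $\theta$ in place of $\gamma_{s,M}$. For $\mu=\pi_{S,M}$ we have $\bar J_\mu=0$ and $\mu[Z_S^6]\le C$. Hence $|\sqrt{\gamma_{s,M}}-\sqrt\theta|\le C/s$, and (\ref{meanrate}) follows.

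By Lemma \ref{lm:1d} and (\ref{mink}),
\[
\dkl(\mu_x\|p)\le\frac C{s-1}\sum_{y\ne x}J_\mu(x,y)+C\sum_k(k+1)\,\mu_x(k)\Big(\sqrt{\Gamma_k}-\sqrt{\gamma_{s-1,M-k}}\Big)^2 .
\]
The terms $k>M/2$ contribute at most $Cs^{-5}\mu[(1+\eta_x)^6]$. For $k\le M/2$, apply (\ref{meanrate}) to $\mu(\cdot\,|\,\eta_x=k)$ on $S\setminus\{x\}$. By additivity, summing over $k$ recovers the quantities $J_\mu(y,z)$ and $\mu[Z_{S\setminus\{x\}}^6]$, with an extra weight $1+\xi_x$ or $1+\eta_x$ inside the sum. The average of this weight over $x$ is bounded, because the particle number is fixed. Averaging over $x$ concludes the proof.
\end{proof}

\subsection{From one site to the whole system}

We now reveal the sites of a set $B$ in a uniformly random order, independent of the configuration. Let $S_s$ be the set of unrevealed sites when $s$ of them remain, and let $x_s\in S_s$ be the next one to be revealed. The chain rule writes a relative entropy as a sum over $s$. The $s$-th term is the expected relative entropy of the conditional law of $\eta_{x_s}$ given $\eta_{B\setminus S_s}$.

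\begin{proposition}[Mean-field log-Sobolev inequality]\label{pr:lsi}
Fix $A<\infty$, and let $M/|B|$ lie in a fixed compact subset of $(0,\infty)$. Uniformly over all laws $\mu$ on $\Omega_{B,M}$ supported on $\{Z_B\le A\}$,
\[
\dkl(\mu\|\pi_{B,M})\le C\,|B|\,\bar J_\mu+o(1)\qquad\text{as }|B|\to\infty .
\]
\end{proposition}

\begin{proof}
Constants may depend on $A$ here. Fix $s_0\ge4$. Apply the chain rule, revealing the last $s_0$ sites together. Let $r:=M/|B|$, and let $r_s$ be the density in $S_s$, which is determined by the revealed sites. Call step $s$ \emph{bad} if $|r_s-r|>r/2$.

Sampling without replacement is dominated in the convex order by sampling with replacement \cite[Theorem 4]{Hoeffding}. Since $Z_B\le A$, this gives $\EE|r_s-r|^6\le C/s^3$. At a bad step, Lemma \ref{lm:canon}(a) bounds the conditional relative entropy by $Cs(1+r_s)\le Cs|r_s-r|^6$. So the bad steps, including possibly the last one, contribute at most $C/s_0$ in total.

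By Lemma \ref{lm:site} and additivity, a good step $s>s_0$ contributes at most $C\bar J_\mu+C/s^2$ in expectation. If the last step is good, it involves one of finitely many irreducible finite systems. Each has a finite log-Sobolev constant, so this step contributes at most $C(s_0)\bar J_\mu$. Altogether,
\[
\dkl(\mu\|\pi_{B,M})\le\left(C|B|+C(s_0)\right)\bar J_\mu+C/s_0 .
\]
Let $s_0\to\infty$ slowly enough that $C(s_0)\le|B|$.
\end{proof}

We also need a cruder estimate that tolerates piles. From now on, $\varphi:=\Phi(\rho)$ and $\varphi':=\Phi'(\rho)$.

\begin{lemma}[Entropy per site]\label{lm:crude}
For every law $\mu=h\pi$ on $\Omega$ and every integer $K\ge1$,
\[
\Ent(h)\le CK\left(\trel\,\cD(\sqrt h)+n\,\mu\big[|\bar g-\varphi|\big]+\sqrt n\right)+C\mu\Big[\sum_x\eta_x\one_{\eta_x\ge K}\Big].
\]
\end{lemma}

\begin{proof}
We have $\Ent(h)\le\dkl(\mu\|\nu_\varphi^{\otimes V})$, and we apply the chain rule to the right-hand side. The step $s=1$ contributes at most $C$, by (\ref{tails}). For $s\ge2$, use Lemma \ref{lm:1d} with $p=\nu_\varphi$, so that $b_k=\varphi$. The terms $k\ge K$ contribute at most $\frac Cn\mu[\sum_x\eta_x\one_{\eta_x\ge K}]$ in expectation. By (\ref{mink}) and (\ref{walk}), the terms $k<K$ contribute at most
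\[
CK\Big(\frac{\trel}n\,\cD(\sqrt h)+\EE\big|\bar g_{S_{s-1}}-\varphi\big|\Big).
\]
Finally, $\EE|\bar g_{S_{s-1}}-\bar g|\le(s-1)^{-1/2}$. Sum over $s$.
\end{proof}

\subsection{From the complete graph to a network}

\begin{lemma}[Piles force dissipation]\label{lm:piles}
There is a constant $A$ such that, for every $B\subseteq V$ with $|B|\ge\sqrt n$ and every law $\mu=h\pi$,
\[
\mu(Z_B>A)\le C\,\frac{\thit}n\,\cD(\sqrt h)+n^{-10}.
\]
\end{lemma}

\begin{proof}
Let $\chi:=\min\{1,\exp(n^{1/24}(Z_B-A))\}$. Adding a particle increases $Z_B$ by at most $n^{-1/12}$, so it multiplies $\chi$ by a factor between $1$ and $1+o(1)$. Consider the weights
\[
w_x(\xi):=\chi(\xi)\,\frac{(1+\xi_x)^6\,\one_{x\in B}}{\sum_{y\in B}(1+\xi_y)^6},\qquad w'_x(\xi):=\chi(\xi)\,\frac{1+\xi_x}{n+m-1}.
\]
Let $a$ and $a'$ be the corresponding values of (\ref{ibp}). Both weights have total mass $\chi(\xi)\le1$. For $u=\sqrt{h^\xi}$ we therefore have $\sqrt{\langle w,u^2\rangle}\le\sqrt{\langle w',u^2\rangle}+\max u-\min u$. By (\ref{walk}) and Minkowski's inequality,
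\begin{equation}\label{aa}
\sqrt a\le\sqrt{a'}+2\sqrt{\tfrac{\thit}n\,\cD(\sqrt h)} .
\end{equation}

Now use the left-hand side of (\ref{ibp}). Choose a constant $\sigma>0$ with $\frac m{n+m-1}\le1-4\sigma$. Then $a'\le(1-4\sigma)\mu[\chi]$. Since $g(k)k^6\ge(1-\sigma)(1+k)^6-C$, we can choose $A$ so that
\[
\sum_{x\in B}g(\eta_x)\eta_x^6\ge(1-2\sigma)\sum_{x\in B}(1+\eta_x)^6\qquad\text{whenever }Z_B(\eta)\ge A-1 .
\]
Elsewhere $\chi\le e^{-n^{1/24}}$. Hence $a\ge(1-3\sigma)\mu[\chi]-e^{-n^{1/24}}$. Inserting both bounds into (\ref{aa}) proves the claim, because $\mu(Z_B>A)\le\mu[\chi]$.
\end{proof}

Consider a partition of $V$ into $N$ \emph{cells}, each of size at least $\sqrt n$. Let $\Pi$ be the orthogonal projection that averages a vector over each cell, and let $\kappa$ be such that
\begin{equation}\label{kappa}
|u-\Pi u|^2\le\kappa\,\cE(u)\qquad\text{for all }u\in\dR^V .
\end{equation}
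With $A$ from Lemma \ref{lm:piles}, put $Z:=\max_BZ_B$ and $\zeta:=\min\{1,(A+1-Z)_+\}$, where $B$ runs over the cells. Define
\[
\cI(f):=\sum_B\frac1{|B|}\sum_{x,y\in B}\hat\pi\Big[(1+\xi_x)\big(f^\xi(x)-f^\xi(y)\big)^2\Big].
\]

\begin{lemma}[Removing the piles]\label{lm:cut}
Let $f\ge0$ satisfy $\pi[f^2]=1$, and let $b:=\frac{\thit}n\cD(f)+n^{-10}$. Then
\[
\pi\left[f^2(1-\zeta^2)\right]\le CNb,\qquad \cI(f\zeta)\le C\sqrt{\kappa\,\thit}\ \cD(f)+CN^2b .
\]
\end{lemma}

\begin{proof}
Let $\mu=f^2\pi$. Lemma \ref{lm:piles} gives $\mu(Z>A)\le CNb$, which proves the first bound. Since $Z$ is increasing, only those $\xi$ with $Z(\xi)\le A+1$ contribute to $\cI(f\zeta)$. For these, write
\[
(f\zeta)^\xi=\zeta(\xi)\,\Pi f^\xi+\zeta(\xi)\,v+e,\qquad v:=f^\xi-\Pi f^\xi,\qquad e_x:=f^\xi(x)\left(\zeta(\xi+\delta_x)-\zeta(\xi)\right).
\]
The first term is constant on cells, and the average of $1+\xi_x$ over each cell is at most $A+1$. So the integrand in $\cI(f\zeta)$ is at most $C\sum_x(1+\xi_x)(v_x^2+e_x^2)$. By (\ref{walk}) and (\ref{kappa}),
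\[
\sum_x(1+\xi_x)v_x^2\le(A+1)\sqrt n\,\|v\|_\infty|v|\le C\sqrt{\kappa\,\thit}\ \cE(f^\xi).
\]
By (\ref{ibp}), the contribution of $e$ is at most $C\mu[\sum_x\eta_x(\zeta(\eta)-\zeta(\eta-\delta_x))^2]$. This integrand vanishes unless $A<Z(\eta)\le A+2$. For $x\in B$, the convexity of $Z_B$ gives $|\zeta(\eta)-\zeta(\eta-\delta_x)|\le(1+\eta_x)^5/|B|$. So each cell contributes at most $|B|^{-2}\sum_{x\in B}(1+\eta_x)^{12}\le Z_B^{12}\le C$. The total is at most $CN\mu(Z>A)$.
\end{proof}

We write $\|\cdot\|_2$ for the norm of $L^2(\pi)$, and we set
\begin{equation}\label{tau}
\tau:=\sqrt{\trel\,\thit}\ \le\ T/\sqrt{\log n}.
\end{equation}

\begin{proposition}[Decay in $L^2$]\label{pr:L2}
There is a sequence $\varepsilon_n\to0$ with the following property. If $h$ is a probability density with $\log\|h\|_2^2\le S$, and $\varepsilon_n\le S'\le S$, then
\[
\log\|P_th\|_2^2\le S'\qquad\text{for all}\qquad t\ge C\Big(\frac Sn\,\thit+\tau\log\frac S{S'}\Big).
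\]
\end{proposition}

\begin{proof}
Let $s(t):=\log\|P_th\|_2^2$ and $f:=P_th/\|P_th\|_2$. Then $s'=-2\cD(f)$ and $\pi[f]^2=e^{-s}$. We use the trivial partition $\{V\}$, for which $\kappa=\trel$.

Suppose that $\frac{\thit}n\cD(f)$ is below a small constant, so that $z:=\pi[f^2(1-\zeta^2)]\le\frac12$ by Lemma \ref{lm:cut}. Jensen's inequality gives $\Ent(F^2)\ge\pi[F^2]\log(\pi[F^2]/\pi[F]^2)$ for $F\ge0$. Hence
\[
\Ent(f^2\zeta^2)\ge(1-z)\left(s+\log(1-z)\right)\ge s/2-z .
\]
On the other hand, Proposition \ref{pr:lsi} gives $\Ent(f^2\zeta^2)\le C\cI(f\zeta)+o(1)$. Since $\thit/n\le\tau$, Lemma \ref{lm:cut} now yields $s\le C\tau\cD(f)+o(1)$.

In all cases, therefore, $-s'\ge C^{-1}\min\{n/\thit,\,s/\tau\}$ as long as $s\ge\varepsilon_n$. Integrating this inequality proves the claim.
\end{proof}

\section{Application to mixing times}\label{sec:app}

\subsection{Dissolution of the piles}

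In this section we assume that $\rho$ converges, and we also write $\rho$ for its limit. We work on the time scale
\[
t_\star:=\max\left\{\thit,\ \trel\sqrt{\log n}\right\},
\]
which satisfies $\trel=o(t_\star)$ and $t_\star=\thit+o(T)$. The density of particles held in piles will be measured by
\[
q(\eta):=\rho-\Phi^{-1}(\bar g\wedge\varphi)\in[0,\rho].
\]
We also set $\omega(q):=1-\Phi(\rho-q)$. This function is positive and increasing on $[0,\rho]$, and $\int_0^\rho\dd q/\omega(q)=\alpha$.

\begin{lemma}[Local equilibrium]\label{lm:local}
Consider laws $\mu=h\pi$ with $\trel\,\cD(\sqrt h)=o(n)$. Fix $K$, and let $r_K:=\sum_{k\ge K}k\,\nu_\varphi(k)$. Up to errors that tend to zero in $\mu$-probability,
\[
1-\bar g=\omega(q),\qquad\frac1n\sum_x\eta_x\one_{\eta_x\ge K}\le q+r_K,\qquad\frac{\|\eta\|_G^2}{n\,t_\star}\le q^2,\qquad\frac{\rL W}n=-2q\,\omega(q).
\]
\end{lemma}

\begin{proof}
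Let $p_k(\eta)$ be the proportion of sites holding $k$ particles, and let $b_k:=g(k+1)p_{k+1}-\bar g\,p_k$. Apply (\ref{ibp}) with $w_x(\xi):=\frac1nb_k(\xi)(\one_{\xi_x=k}-p_k(\xi))$. The left-hand side is $\mu[b_k^2]+O(1/n)$. On the right-hand side, $w$ sums to zero. So, with $u=\sqrt{h^\xi}$,
\[
|\langle w,u^2\rangle|=|\langle w,u^2-\bar u^2\rangle|\le\tfrac2n\,|u-\bar u|\,|u| .
\]
By (\ref{walk}) and the bound $\hat\pi[|u|^2]\le n$, we get $\mu[b_k^2]\le2\sqrt{\trel\cD(\sqrt h)/n}+O(1/n)\to0$.

It is thus enough to prove the four relations along any deterministic sequence of configurations on which every $b_k$ tends to zero. Along a subsequence, $\bar g\to\theta$, and $(p_k)$ converges to a probability law $p$ of mean at most $\rho$, with $g(k+1)p(k+1)=\theta p(k)$. This forces $\theta<1$ and $p=\nu_\theta$. Hence $\theta=\Phi(r)$ for some $r\le\rho$, and $q\to\rho-r$.

The first two relations follow. The third follows from the second and from
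\[
\|\eta\|_G\le K\sqrt{n\,\trel}+\sqrt{\thit/n}\ \sum_x\eta_x\one_{\eta_x\ge K},
\]
on letting $n\to\infty$ and then $K\to\infty$. For the last one, note that $k(1-g(k))=o(k)$ and $\sum_kkg(k)\nu_\theta(k)=\theta(r+1)$. Therefore
\[
\frac1n\sum_x\eta_x\,g(\eta_x)=\rho-\sum_kk(1-g(k))\,p_k\ \longrightarrow\ \rho-r+\theta(r+1).
\]
By (\ref{W}), $\rL W/n\to-2(\rho-r)(1-\theta)$, as claimed.
\end{proof}

\begin{proposition}[Dissolution time]\label{pr:drain}\leavevmode
\begin{enumerate}[(i)]
\item Fix $a\in[0,\rho]$ and $t>\int_0^a\dd q/\omega(q)$. If $\|\eta\|_G^2\le(a^2+o(1))\,n\,t_\star$, then $\dkl(P_{tt_\star}(\eta,\cdot)\|\pi)=o(n)$.
\item If $t_\star=\thit$, then $\tmix(1-\varepsilon)\ge(\alpha-o(1))\,\thit$ for every $\varepsilon\in(0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from a deterministic state, and set $v_n(s):=\EE[W(X_{st_\star})]/(n\,t_\star)$. By (\ref{W}), these functions are uniformly bounded and uniformly Lipschitz. By (\ref{dissip}), the function $\iota_n(s):=\frac{\trel}n\cD(\sqrt{h_{st_\star}})$ has integral at most $C\trel/t_\star\to0$. Passing to a subsequence, we may assume that:
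\begin{itemize}
\item $v_n\to v\ge0$ locally uniformly, and $\iota_n\to0$ almost everywhere;
\item on bounded time intervals, the measures $\dd s\,\mathbb P(q(X_{st_\star})\in\dd q)$ converge weakly to $\dd s\,Q_s(\dd q)$, where each $Q_s$ is a law on $[0,\rho]$.
\end{itemize}
By Theorem \ref{th:var} and (\ref{W}), $\|X_{st_\star}\|_G^2/(n\,t_\star)\to v(s)$ in probability. Lemma \ref{lm:local} and dominated convergence then show that, for almost every $s$,
\begin{equation}\label{fluid}
Q_s\big([\sqrt{v(s)},\rho]\big)=1,\qquad v'(s)=-2\int q\,\omega(q)\,Q_s(\dd q).
\end{equation}

(i) By (\ref{fluid}), $(\sqrt v)'\le-\omega(\sqrt v)$ as long as $v>0$. So $v$ vanishes from time $\int_0^a\dd q/\omega(q)$ on, and then $Q_s=\delta_0$ for almost every $s$. Hence there are times $s_n\le t$ at which both $\iota_n(s_n)$ and $\EE[q(X_{s_nt_\star})]$ tend to zero. Lemmas \ref{lm:crude} and \ref{lm:local} give $\limsup\Ent(h_{s_nt_\star})/n\le Cr_K$ for every $K$. Let $K\to\infty$, and recall that entropy is non-increasing.

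(ii) Start from $m\delta_o$, where $nG(o,o)=\thit$. Then $v(0)=\rho^2$. The function $F(\eta):=(G\eta)(o)$ satisfies
\[
F(X_0)=\rho\,\thit,\qquad \rL F=\bar g-g(\eta_o)\ge-(1-\bar g),\qquad F^2\le\frac{\thit}n\,\|\eta\|_G^2 .
\]
Passing to the limit in $\EE[F(X_{s\thit})]/\thit$ gives
\[
\sqrt{v(t)}\ \ge\ \rho-\int_0^t\!\!\int\omega(q)\,Q_s(\dd q)\,\dd s .
\]
On the other hand, as long as $v(t)>0$, (\ref{fluid}) gives
\[
\sqrt{v(t)}\ =\ \rho-\int_0^t\!\!\int\frac q{\sqrt{v(s)}}\,\omega(q)\,Q_s(\dd q)\,\dd s .
\]
Since $q\ge\sqrt{v(s)}$ under $Q_s$, these two relations force $Q_s=\delta_{\sqrt{v(s)}}$ for almost every $s\le t$. Thus $(\sqrt v)'=-\omega(\sqrt v)$, and $v(t)>0$ for all $t<\alpha$. For such $t$, $\EE[\|X_{t\thit}\|_G^2]$ is of order $n\,\thit$. Corollary \ref{co:partial} then shows that $t\,\thit<\tmix(1-\varepsilon)$ for large $n$.
\end{proof}

\subsection{Relaxation of the slow modes}\label{sec:modes}

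The next lemma replaces the division of a torus into boxes. Its proof uses correlated sampling, as in \cite{Holenstein}.

\begin{lemma}[Every network has good cells]\label{lm:cells}
For every $N\le n$, there is a partition of $V$ into $N$ cells, whose sizes differ by at most one, such that (\ref{kappa}) holds with $\kappa=CN^{-1/4}\,\thit$.
\end{lemma}

\begin{proof}
Let $\sigma:=N^{-1/4}$ and $K:=(I-\sigma^2\thit\Delta)^{-1}$. This matrix is symmetric, stochastic and positive definite. Its diagonal entries are at most $\frac1n+G(x,x)/(\sigma^2\thit)$, so all its entries are at most $2/(\sigma^2n)$.

Sample $\lceil\sigma^{-3}\rceil$ independent uniform vertices $z_1,z_2,\dots$. Each $x\in V$ accepts each $z_i$ independently, with probability $\sigma^2nK(x,z_i)/2$. Let $z(x)$ be the first point that $x$ accepts. It exists with probability at least $1-e^{-1/(2\sigma)}\ge1-2\sigma$, and it then has law $K(x,\cdot)$.

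Group the vertices into classes according to the index of their first accepted point, with one more class for those that accept none. List $V$ class by class, and cut the list into $N$ consecutive cells. Let $F$ be the union of the cells that are not contained in a single successful class. Then $\EE|F|\le C\sigma n$, and for every $u$,
\[
|u-\Pi u|^2\le\sum_{x\notin F}\big(u(x)-u(z(x))\big)^2+\sum_{x\in F}u(x)^2 .
\]
For $u=\psi_k$, the first sum has expectation at most $2\langle\psi_k,(I-K)\psi_k\rangle\le2\sigma^2\thit\lambda_k$. Call $k\ge1$ \emph{low} if $\lambda_k\le1/(\sigma\thit)$. By (\ref{walk}) there are at most $1/\sigma$ low indices, so
\[
\EE\sum_{k\text{ low}}\frac{|\psi_k-\Pi\psi_k|^2}{\lambda_k}\le2\sigma\,\thit+\frac{\thit}n\,\EE|F|\le C\sigma\,\thit .
\]
Fix a partition that achieves this bound. By Cauchy--Schwarz, $|u-\Pi u|^2\le C\sigma\thit\,\cE(u)$ on the span of the low modes. On the span of the other non-constant modes, $|u|^2\le\sigma\thit\,\cE(u)$. The claim follows.
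\end{proof}

For the rest of this section we rescale time so that $\trel=1$. We write $L:=\log n$ and assume that
\begin{equation}\label{lowdim}
\thit\le L^3 .
\end{equation}
Set $\delta:=L^{-20}$ and $N:=\lceil L^{400}\rceil$, and take the partition from Lemma \ref{lm:cells}. Then $\kappa\le\delta^2$ and $\sqrt{\kappa\,\thit}\le\delta^2$. The coarse-grained density fluctuation is
\[
Y(\eta):=\Pi\eta-\rho .
\]
We call a law $\mu=h\pi$ \emph{warm} if $\|h\|_2\le e^{n/N^3}$. The semi-group preserves this property.

\begin{lemma}[Coarse-graining]\label{lm:coarse}
Let $\mu=h\pi$ be warm. Write $\cD:=\cD(\sqrt h)$, $\cY:=\mu[|Y|^2]$ and $\cG:=\mu[\|Y\|_G^2]\le\cY$. Then, for all $k\ge1$,
\begin{align}
\Ent(h)&\le(1+\delta)\frac{\varphi'}{2\varphi}\,\cY+C\delta^2\cD+L^C,\label{ca}\\
\mu\left[|\Pi g(\eta)-\varphi-\varphi'Y|^2\right]&\le C\delta^2(\cY+\cD)+L^C,\label{cb}\\
\mu\left[\langle\psi_k,\eta-\Pi\eta\rangle^2+\langle\psi_k,g(\eta)-\Pi g(\eta)\rangle^2\right]&\le\lambda_kL^3\left(C\delta^2\cD+L^C\right),\label{cc}\\
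\varphi'\,\cY&\le2\sqrt{\varphi\,\cG\,\cD}+C\delta(\cY+\cD)+L^C.\label{cd}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{lm:canon}(a) gives $\pi\le Cn\,\nu_\varphi^{\otimes V}$. By Bernstein's inequality, the conditions
\begin{equation}\label{typical}
\|Y\|_\infty\le N^{-1/2},\qquad|\bar g-\varphi|\le N^{-1/2}
\end{equation}
fail with $\pi$-probability at most $e^{-n/(CN^2)}$. Since $\mu$ is warm, they fail with $\mu$-probability at most $n^{-100}$. All the quantities below are polynomially bounded, so this event contributes $o(1)$ and we ignore it.

\emph{Entropy inside the cells.} For each value $y$ of $Y$, let $\nu^y:=\bigotimes_x\nu_{\Phi(\rho+y_x)}$. Lemma \ref{lm:canon}(a) gives $\nu^y(Y=y)\ge(Cn)^{-N}$. Moreover $\nu^y(\cdot\,|\,Y=y)=\pi(\cdot\,|\,Y=y)$, and this law is a product of equilibrium laws on the cells. We claim that
\begin{equation}\label{K}
\cK:=\sum_y\mu(Y=y)\,\dkl\big(\mu(\cdot\,|\,Y=y)\,\|\,\nu^y\big)\le C\delta^2\cD+L^C .
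\end{equation}
Write $\Ent(\cdot\,|\,Y)$ for the entropy under $\pi(\cdot\,|\,Y)$, averaged over $Y$. This functional is subadditive and at most $\Ent(\cdot)$. Hence
\[
\cK\le\Ent(h\,|\,Y)+L^C\le\Ent(h\zeta^2\,|\,Y)+\Ent\big(h(1-\zeta^2)\big)+L^C .
\]
For the first term, we tensorize entropy over the cells and apply Proposition \ref{pr:lsi} in each. This gives the bound $C\cI(\sqrt h\,\zeta)+L^C$, which is at most $C\delta^2\cD+L^C$ by Lemma \ref{lm:cut}. For the second term, let $z:=\pi[h(1-\zeta^2)]$. Jensen's inequality gives the bound $z\log(\|h\|_2^2/z^2)\le2zn/N^3+1$, which is at most $C\delta^2\cD+C$ by Lemma \ref{lm:cut}. This proves (\ref{K}).

\emph{Proof of (\ref{ca}).} Let $I(y):=\dkl(\nu_{\Phi(\rho+y)}\|\nu_\varphi)=\frac{\varphi'}{2\varphi}y^2+O(|y|^3)$. On $\{Y=y\}$ we have
\begin{equation}\label{tilt}
\log\big(\nu^y/\nu_\varphi^{\otimes V}\big)=\sum_xI(y_x).
\end{equation}
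Thus $\Ent(h)\le\dkl(\mu\|\nu_\varphi^{\otimes V})\le\cK+\mu[\sum_xI(Y_x)]$. Now use (\ref{K}) and (\ref{typical}).

\emph{Proof of (\ref{cb}) and (\ref{cc}).} We use the entropy inequality
\[
\mu[F\,|\,Y=y]\le\dkl\big(\mu(\cdot\,|\,Y=y)\,\|\,\nu^y\big)+\log\nu^y[e^F].
\]
First take $F=|\Pi g(\eta)-\Phi(\rho+y)|^2$. Hoeffding's inequality in each cell gives $\nu^y[e^F]\le C^N$. Since $|\Phi(\rho+y)-\varphi-\varphi'y|\le\delta|y|$ under (\ref{typical}), we obtain (\ref{cb}).

Next let $a:=\psi_k-\Pi\psi_k$. By (\ref{walk}), $n\|a\|_\infty^2\le4\lambda_kL^3$. Let $R$ be either $\langle a,\eta\rangle$ or $\langle a,g(\eta)\rangle$. Under $\nu^y$ it is a sum of independent sub-exponential variables, with total mean zero. On $\Omega$ it satisfies $R^2\le Cn\lambda_kL^3$. By Bernstein's inequality, the function $F=C^{-1}\min\{R^2/(\lambda_kL^3),\,n\}$ has $\nu^y[e^F]\le C$. This proves (\ref{cc}).

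\emph{Proof of (\ref{cd}).} Let $w(\xi):=\Pi\xi-\bar\xi$ if this vector has supremum norm at most $2N^{-1/2}$, and let $w(\xi):=0$ otherwise. Under (\ref{typical}), $w(\eta-\delta_x)=Y-\Pi\delta_x+\frac1n$. So the left-hand side of (\ref{ibp}) is at least
\[
\mu\left[\langle\Pi g(\eta)-\varphi,Y\rangle\right]-CN\ \ge\ \varphi'\cY-C\delta(\cY+\cD)-L^C,
\]
by (\ref{cb}). For the right-hand side, put $u=\sqrt{h^\xi}$. Since $w$ sums to zero, (\ref{walk}) gives
\[
\langle w,u^2\rangle\le2\|w\|_G\,\|u\|_\infty\sqrt{\cE(u)}\le2\|w\|_G\sqrt{\overline{u^2}\,\cE(u)}+2\|w\|_G\sqrt{\thit/n}\ \cE(u).
\]
As $\|w\|_G\le2\sqrt{n/N}$, the last term contributes at most $\delta\cD$. Finally, (\ref{ibp}) and (\ref{typical}) give
\[
\hat\pi\left[\|w\|_G^2\,\overline{u^2}\right]\le\mu\Big[\bar g\,\big(\|Y\|_G+\sqrt{2N/n}\big)^2\Big]+o(1)\le(1+\delta)\,\varphi\,\cG+1 .
\]
The Cauchy--Schwarz inequality and the bound $\sqrt\cD\le\delta\cD+1/\delta$ complete the proof.
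\end{proof}

\begin{proposition}[Diffusive relaxation]\label{pr:modes}
Assume (\ref{lowdim}), with $\trel=1$. In (i) and (ii), the law of $X_0$ is assumed to be warm.
\begin{enumerate}[(i)]
\item For $t\le\beta L$, we have $\Ent(h_t)\le Ce^{-2\varphi't}\,\Ent(h_0)+L^C$. In particular, $\Ent(h_{\beta L})\le L^C$.
\item If $\EE[\langle\psi_k,X_t\rangle^2]\le L^4\lambda_k$ for all $k\ge1$ and $t\in[0,1]$, then $\Ent(h_1)\le L^C$.
\item For every $\varepsilon\in(0,1)$, $\tmix(1-\varepsilon)\ge(\beta-o(1))L$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) In (\ref{cd}), use $2\sqrt{\varphi\cG\cD}\le\frac{\varphi'}2\cY+\frac{2\varphi}{\varphi'}\cD$. Together with (\ref{ca}), this gives, for every warm law,
\begin{equation}\label{sharp}
\cY\le(1+C\delta)\frac{4\varphi}{\varphi'^2}\,\cD+L^C,\qquad\Ent(h)\le(1+C\delta)\frac2{\varphi'}\,\cD+L^C .
\end{equation}
The claim follows from (\ref{dissip}) and Gr\"onwall's lemma, since $\delta L\to0$.

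(ii) By (\ref{walk}), at most $L^7$ indices $k\ge1$ have $\lambda_k\le L^4$. For these, write $\langle\psi_k,Y\rangle=\langle\psi_k,\eta\rangle-\langle\psi_k,\eta-\Pi\eta\rangle$, and use the hypothesis and (\ref{cc}). With (\ref{sharp}), we obtain
\[
\cG\le L^{-4}\cY+CL^{10}\delta^2\cD+L^C\le CL^{-4}\cD+L^C .
\]
Then (\ref{cd}) and (\ref{ca}) give $\Ent(h_t)\le CL^{-2}\cD(\sqrt{h_t})+L^C$ for $t\in[0,1]$. Hence $\Ent(h_1)\le Cn\,e^{-L^2/C}+L^C$.

(iii) Let $b:=\sqrt n/N^2$. Rounding the cell counts gives a value $y$ of $Y$ that is within $1/|B|$ of $b\,\Pi\psi_1$ on each cell $B$. Thus $|y-b\,\Pi\psi_1|\le1$, and $\|y\|_\infty\le1/N$ by (\ref{walk}).

Start the process from $\pi(\cdot\,|\,Y=y)$. By (\ref{tilt}), $\pi(Y=y)\ge\nu_\varphi^{\otimes V}(Y=y)\ge e^{-Cb^2}$. So this law is warm, and its entropy is at most $Cb^2$. The function $a(t):=\EE\langle\psi_1,X_t\rangle$ satisfies $a(0)=\langle\psi_1,y\rangle\ge b(1-\kappa)-1\ge b/2$, and
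\[
a'(t)=-\EE\langle\psi_1,g(X_t)\rangle=-\varphi'a(t)-e(t),
\]
where
\[
e(t):=\EE\big\langle\psi_1,\ (I-\Pi)\big(g(X_t)-\varphi'X_t\big)+\Pi g(X_t)-\varphi-\varphi'Y(X_t)\big\rangle .
\]
By (\ref{cb}), (\ref{cc}) and (\ref{sharp}), $e(t)^2\le L^{-30}\cD(\sqrt{h_t})+L^C$. By (\ref{dissip}) and (i), it follows that for $t\le\beta L$,
\[
\int_t^{t+1}|e(s)|\,\dd s\le CL^{-15}\,b\,e^{-\varphi't}+L^C .
\]
Duhamel's formula now gives $a(t)\ge\frac b4e^{-\varphi't}-L^C$ for $t\le\beta L$.

Fix $\sigma\in(0,1)$ and take $t=(1-\sigma)\beta L$. Then $a(t)\ge n^{\sigma/3}$ for large $n$. The same lower bound must hold from some deterministic initial state. Corollary \ref{co:partial} then shows that $t<\tmix(1-\varepsilon)$.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem \ref{th:main}]
Passing to a subsequence, we may assume that $\rho$ converges. We may also assume that the ratio $\thit/\trel$ stays on one side of each of the thresholds $\sqrt{\log n}$ and $\log^3n$.

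\emph{Lower bound.} If $\thit\ge\trel\sqrt{\log n}$, Proposition \ref{pr:drain}(ii) gives $\tmix(\varepsilon)\ge\alpha\,\thit-o(T)$. Otherwise this bound is trivial. If $\thit\le\trel\log^3n$, Proposition \ref{pr:modes}(iii) gives $\tmix(\varepsilon)\ge\beta\,\trel\log n-o(T)$. Otherwise this bound is trivial as well.

\emph{Three reductions.} The truncation (\ref{trunc}), Proposition \ref{pr:L2} and (\ref{tau}) have the following consequences.
\begin{enumerate}[(A)]
\item If $\thit>\trel\log^3n$, then $\tau\log n=o(T)$. So a law with relative entropy $o(n)$ comes within distance $\varepsilon$ of $\pi$ in time $o(T)$.
\item If $\thit\le\trel\log^3n$, a law $\mu$ with relative entropy $o(n)$ is within distance $\varepsilon/2$ of a law $\tilde\mu\le2\mu$ that becomes warm in time $o(\thit)+C\tau\log N=o(T)$.
\item A law with relative entropy at most $\log^Cn$ comes within distance $\varepsilon/2$ of $\pi$ in time $o(\thit)+O(\tau\log\log n)=o(T)$.
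\end{enumerate}

\emph{Upper bound.} Proposition \ref{pr:drain}(i) with $a=\rho$ applies to every initial state. So the relative entropy is $o(n)$ at time $\alpha\,\thit+o(T)$. If $\thit>\trel\log^3n$, we conclude by (A). Otherwise we apply (B), then Proposition \ref{pr:modes}(i), then (C). These steps take time $\beta\,\trel\log n+o(T)$. This proves (\ref{main:location}).

\emph{Window.} Start from any $\eta$, and let $t_0:=\tmix(\eta,1-\varepsilon)$. We have just shown that $t_0\le CT$. By Corollary \ref{co:partial},
\[
\EE\left[\|X_{t_0}\|_G^2\right]=O(\sqrt n\,T).
\]
Since $T\le2t_\star\sqrt{\log n}$, we have $\|X_{t_0}\|_G^2\le n^{3/4}t_\star$ with probability $1-o(1)$. From such states, Proposition \ref{pr:drain}(i) applies with $a=0$ and any fixed $t>0$. From the other states, the relative entropy is at most $Cn$. By the Markov property and the convexity of entropy, the law of $X_{t_1}$ has relative entropy $o(n)$ for some $t_1=t_0+o(T)$.

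If $\thit>\trel\log^3n$, we conclude by (A). Otherwise apply (B) at time $t_1$. The resulting law remains dominated by twice the law of the original process. So by Corollary \ref{co:partial}, once it is warm, it satisfies the hypothesis of Proposition \ref{pr:modes}(ii). After a further time $\trel=o(T)$, its relative entropy is at most $\log^Cn$, and (C) applies.

In both cases $\tmix(\eta,\varepsilon)\le t_0+o(T)$. The sequence of initial states was arbitrary, so this proves (\ref{main:window}).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AF} D. Aldous and J. A. Fill. \emph{Reversible Markov Chains and Random Walks on Graphs}. Unfinished monograph, 2002.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232, 2006.

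\bibitem{CY} C.-C. Chang and H.-T. Yau. Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium. \emph{Comm. Math. Phys.} 145, 1992.

\bibitem{Chen} J. P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304, 2026.

\bibitem{GMT} S. Goel, R. Montenegro and P. Tetali. Mixing time bounds via the spectral profile. \emph{Electron. J. Probab.} 11, 2006.

\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 2009.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118, 1988.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187, 2026.

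\bibitem{HS1} J. Hermon and J. Salez. A version of Aldous' spectral-gap conjecture for the zero range process. \emph{Ann. Appl. Probab.} 29, 2019.

\bibitem{HS2} J. Hermon and J. Salez. Cutoff for the mean-field zero-range process with bounded monotone rates. \emph{Ann. Probab.} 48, 2020.

\bibitem{Hoeffding} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 1963.

\bibitem{Holenstein} T. Holenstein. Parallel repetition: simplification and the no-signaling case. \emph{Theory Comput.} 5, 2009.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{Lacoin} H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44, 2016.

\bibitem{LP} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

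\bibitem{LY} S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156, 1993.

\bibitem{MS} M. Merle and J. Salez. Cutoff for the mean-field zero-range process. \emph{Ann. Probab.} 47, 2019.

\bibitem{Morris} B. Morris. Spectral gap for the zero range process with constant rate. \emph{Ann. Probab.} 34, 2006.

\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

\bibitem{PS} F. Pedrotti and J. Salez. The local product condition implies cutoff. arXiv:2607.05345, 2026.

\bibitem{Salez} J. Salez. Universality of cutoff for exclusion with reservoirs. \emph{Ann. Probab.} 51, 2023. arXiv:2201.03463.

\bibitem{SalezCurv} J. Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26, 2024.

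\bibitem{Spitzer} F. Spitzer. Interaction of Markov processes. \emph{Adv. Math.} 5, 1970.

\bibitem{Tran} H.-Q. Tran. The mean-field zero-range process with unbounded monotone rates: mixing time, cutoff, and Poincar\'e constant. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.

\end{thebibliography}

\end{document}
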